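\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\title{Maximal amenability and disjointness in II$_1$ factors of positive entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand\norm[1]{\left\lVert#1\right\rVert}
\newcommand{\Sg}{\mathcal{S}}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem*{conj*}{Conjecture}
\newtheorem*{defn*}{Definition}
\newtheorem*{que*}{Question}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\maketitle

\begin{abstract}
We prove that every separable II$_1$ factor satisfies the Peterson--Thom conjecture and Popa's coarseness conjecture relative to a single subalgebra without positive 1-bounded entropy. In a factor of positive entropy, both conjectures therefore hold for the algebra generated by a generic unitary. The argument also shows that absorption in free products is stable under $\norm{\cdot}_2$-perturbations, and it proves the two conjectures for the free group factors without strong convergence of random matrices.
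\end{abstract}

\section*{Introduction}
By Connes' theorem \cite{connes76}, the amenable subalgebras of a II$_1$ factor are known up to isomorphism, so what remains to be understood is their position. Popa \cite{popa83} found the first concrete maximal amenable subalgebra, the generator masa of a free group factor. Cameron, Fang, Ravichandran and White \cite{CFRW} added the radial masa to the list. Houdayer \cite{houdayer} and Wen \cite{wen} then showed, for the generator masa and the radial masa respectively, that these algebras contain every amenable subalgebra which they meet diffusely. Both results are cases of a prediction of Peterson and Thom \cite{PT}:

\begin{conj*}
Each diffuse amenable subalgebra of a free group factor has exactly one maximal amenable extension.
\end{conj*}

Popa \cite{popacoarse} conjectured in addition that this extension is always coarse, in the following sense.

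\begin{defn*}
A von Neumann subalgebra $P\subset M$ is coarse if the $P$-$P$-bimodule $L^2(M)\ominus L^2(P)$ embeds in a multiple of $L^2(P)\otimes L^2(P)$.
\end{defn*}

Both conjectures are now theorems. The proof uses Hayes' 1-bounded entropy $h(Q:M)$ \cite{hayes18}, which comes from the work of Voiculescu \cite{voiculescu} and Jung \cite{jung}. Every diffuse amenable subalgebra lies in a unique maximal subalgebra $P$ with $h(P:M)\leq 0$, called a \textit{Pinsker algebra}, and Pinsker algebras are coarse. The difficulty is to show that they are amenable. For the free group factors, Hayes \cite{hayes22} reduced this to a strong convergence statement for tensor products of random matrices, which was proved by Belinschi and Capitaine \cite{BC} and by Bordenave and Collins \cite{BoC}; see \cite{HJKE} for the consequences. More recently, Shlyakhtenko \cite{shlyakhtenko} showed that the radial masa is freely complemented. Ariza Mej\'{\i}a, Chifan, Fern\'andez Quero and Ioana \cite{ACFI} proved absorption for the algebras of maximal amenable subgroups of hyperbolic groups.

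In a general II$_1$ factor uniqueness fails, even when the entropy is infinite, and there may be non-amenable Pinsker algebras. This leaves the following problem.

\begin{que*}
How far can an arbitrary II$_1$ factor be from satisfying the conjecture of Peterson and Thom?
\end{que*}

We show that all failures take place in one subalgebra. Subalgebras are allowed to have their own unit $1_Q\neq 1$. We call a diffuse subalgebra $Q$ \textit{null} if $h(Q\oplus A:M)\leq 0$, where $A$ is diffuse abelian with unit $1-1_Q$. We write $\prec$ for Popa's intertwining relation \cite{popa06} and put $h(M)=h(M:M)$.

\begin{thm*}
Let $M$ be a separable II$_1$ factor. There is a subalgebra $N\subset M$, either zero or null without amenable direct summand, with the following properties.
\begin{enumerate}[(1)]
\item If $Q\subset M$ is null and has no amenable direct summand, then $Q$ can be conjugated into an amplification of $N$: there are partial isometries $v_1,v_2,\ldots\in M$ with $\sum_k v_kv_k^*=1_Q$ and $v_k^*Qv_l\subset N$ for all $k,l$.
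\item If $A\subset M$ is unital, diffuse and amenable, and $A\not\prec N$, then $A$ has a unique maximal amenable extension $P$. Moreover $P$ is coarse, and it contains every amenable subalgebra which it meets diffusely.
\item If $h(M)>0$, then (2) applies to $A=W^*(u)$ for every $u$ in a dense $G_\delta$ subset of the unitary group of $M$.
\end{enumerate}
Furthermore, up to unitary conjugacy, only countably many unital Pinsker algebras of $M$ are non-amenable factors.
\end{thm*}

By (1), any two choices of $N$ can be conjugated into amplifications of each other. The theorem assumes no free product decomposition, deformation or boundary action. Part (3) covers every factor generated by a tuple of free entropy dimension larger than $1$, since these have $h(M)=\infty$ \cite{jung,hayes18}.

The theorem comes from a rigidity property of non-amenable null algebras. A null algebra which nearly contains a suitable \textit{finite} subset of a non-amenable Pinsker factor is, uniformly on its unit ball, nearly contained in that factor (Theorem~\ref{thm:stable}). We deduce a linear estimate of the same kind for free products (Theorem~\ref{thm:free}). For a free group factor this forces $N=0$, which proves the conjectures of Peterson--Thom and Popa again, without strong convergence (Corollary~\ref{cor:PT}).

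Our approach is to compare Pinsker algebras with one another. Hayes, Jekel and Kunnawalkam Elayavalli \cite{HJKE} showed that two of them either have conjugate corners or are mutually coarse. We observe that spectral gap excludes the second possibility when the algebras are non-amenable and close on a finite set. This use of non-amenability is modelled on Popa's spectral gap rigidity \cite{popa07}. Passing from such a local statement to countability is a separability argument which goes back to Connes \cite{connes80}.

\section*{Proof of the Theorem}
Let $(M,\tau)$ be a separable II$_1$ factor. For a subalgebra $Q$, let $E_Q$ be the orthogonal projection of $L^2(M)$ onto $L^2(Q)$. It is contractive for the operator norm on $M$. Two subalgebras \textit{meet diffusely} if they have the same unit and their intersection is diffuse.

Recall from \cite[Theorem 2.1, Corollary 2.3]{popa06} that $Q\prec P$ means that there are projections $e\in Q$, $f\in P$, a normal unital $*$-homomorphism $\phi:eQe\to fPf$ and a non-zero partial isometry $v\in eMf$ with $xv=v\phi(x)$ for all $x\in eQe$. This fails if and only if there are unitaries $w_k\in Q$ with $\norm{E_P(xw_ky)}_2\to0$ for all $x,y\in M$.

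We use the following results of Hayes \cite{hayes18}, which are also collected in \cite{HJNS,HJKE}. They concern unital diffuse subalgebras of tracial von Neumann algebras.
\begin{enumerate}
\item[(H1)] The quantity $h(Q:M)$ is an invariant of the tracial inclusion $Q\subset M$. If $Q_1\subset Q_2\subset M_2\subset M_1$, then $h(Q_1:M_1)\leq h(Q_2:M_2)$. Also $h(Q:M)=h(Q:M^\omega)$ for every free ultrafilter $\omega$.
\item[(H2)] If $Q$ is amenable, then $h(Q:M)\leq0$.
\item[(H3)] The condition $h(\,\cdot:M)\leq0$ passes to the algebra generated by an increasing chain, and to the algebra generated by two subalgebras which meet diffusely.
\item[(H4)] If $P$ is maximal subject to $h(P:M)\leq0$, then $P$ is coarse. (This follows from \cite[Theorem 3.8]{hayes18}, which says that adjoining the singular subspace does not increase entropy.)
\end{enumerate}
Note that (H4) does not require $P$ to be amenable.

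Two diffuse abelian subalgebras of $M$ with the same unit $e$ are conjugate by a unitary of $eM^\omega e$ \cite[Lemma 7.1]{popaorth}. Hence, by (H1), the definition of a null algebra does not depend on the choice of $A$. We say that $P$ is a \textit{Pinsker algebra} if it is maximal among the null subalgebras with unit $1_P$.

\begin{lem}\label{lem:null}
\begin{enumerate}[(1)]
\item Diffuse amenable subalgebras are null. Non-zero diffuse subalgebras and unitary conjugates of null algebras are null.
\item Each null algebra $Q$ lies in a unique Pinsker algebra $\Pi(Q)$ with unit $1_Q$. A Pinsker algebra contains every null algebra which it meets diffusely.
\item A finite or countable direct sum of null algebras with orthogonal units is null.
\item If $P$ is a Pinsker algebra and $e\in P$ is a non-zero projection, then $ePe$ is a Pinsker algebra.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $Q_0\subset Q$ be diffuse, and choose a diffuse abelian $A_0\subset Q$ with unit $1_Q-1_{Q_0}$. Then $Q_0\oplus A_0\oplus A\subset Q\oplus A$, so (H1) applies. The other statements are immediate from (H1) and (H2).

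(2) Adding a fixed diffuse abelian algebra with unit $1-1_Q$, we see that (H3) holds for null algebras with unit $1_Q$. The statement on chains and Zorn's lemma give a Pinsker algebra containing $Q$. The statement on joins gives the absorption property, and hence uniqueness.

(3) Let $Q_j$ be the given algebras, and choose diffuse abelian $A_j\subset Q_j$ with unit $1_{Q_j}$. Each $D_j=Q_j\oplus\bigoplus_{k\neq j}A_k$ is null by the definition, and it contains $\bigoplus_k A_k$. By (2), all $D_j$ lie in $\Pi(\bigoplus_kA_k)$. So does the algebra $\bigoplus_jQ_j$ which they generate.

(4) Put $f=1_P-e$. By (1) and (3), $\Pi(ePe)\oplus fPf$ is null. It meets $P$ diffusely, so it lies in $P$. Thus $\Pi(ePe)=ePe$.
\end{proof}

Let $B_1,B_2$ be subalgebras with units $p_1,p_2$. Call $\xi\in p_1L^2(M)p_2$ a \textit{coarse vector} if the functional $x\otimes y^{\mathrm{op}}\mapsto\langle x\xi y,\xi\rangle$ extends normally to $B_1\overline{\otimes}B_2^{\mathrm{op}}$. The coarse vectors form the largest closed $B_1$-$B_2$-subbimodule that embeds in a multiple of $L^2(B_1)\otimes L^2(B_2)$. Its orthogonal complement in $p_1L^2(M)p_2$ is a $B_1$-$B_2$-bimodule, which we denote by $\Sg(B_1,B_2)$. Taking adjoints exchanges $\Sg(B_1,B_2)$ and $\Sg(B_2,B_1)$. We say that $B_1$ and $B_2$ are \textit{mutually coarse} if $\Sg(B_1,B_2)=0$. This property passes to subalgebras of $B_1$ and $B_2$.

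For a unitary $u\in M$ and projections $e\in B_1$, $f\in B_2$, we have
\begin{equation}\label{eq:corner}
\begin{split}
\Sg(B_1,uB_2u^*)&=\Sg(B_1,B_2)u^*,\\
\Sg(eB_1e,fB_2f)&=e\,\Sg(B_1,B_2)f.
\end{split}
\end{equation}
For the second identity, note that the functional of a vector $\xi=e\xi f$ factors through compression by $e\otimes f^{\mathrm{op}}$. So $\xi$ is coarse for the corners exactly when it is coarse for $B_1,B_2$.

The next proposition is the form we need of the dichotomy in \cite{HJKE}. Its proof is a version of the $2\times2$ matrix trick used there and in \cite{popacoarse}.

\begin{prop}\label{prop:link}
Let $P_1,P_2$ be Pinsker algebras and let $\xi,\eta\in\Sg(P_1,P_2)$. Then
\[\xi^*\eta\in L^1(P_2)\quad\text{and}\quad\xi\eta^*\in L^1(P_1).\]
The polar part $v$ of $\xi$ also belongs to $\Sg(P_1,P_2)$, and it satisfies $v^*P_1v\subset P_2$ and $vP_2v^*\subset P_1$. In particular, if $P_1$ and $P_2$ are not mutually coarse, then $P_1\prec P_2$.
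\end{prop}
\begin{proof}
Write $p_i=1_{P_i}$, and suppose first that $p_1p_2=0$. Let $A$ be diffuse abelian with unit $1-p_1-p_2$. By Lemma~\ref{lem:null} we can form $D=\Pi(P_1\oplus P_2\oplus A)$. By (H4), every vector of $p_1(L^2(M)\ominus L^2(D))p_2$ is coarse for $P_1,P_2$. Hence
\[\Sg(P_1,P_2)\subset p_1L^2(D)p_2.\]
The algebra $p_2Dp_2$ is null and contains $P_2$, so it equals $P_2$. Therefore $\xi^*\eta\in L^1(P_2)$.

In general, write $p_1=\sum_a e_a$ and $p_2=\sum_b f_b$ as finite sums of non-zero projections of $P_1$ and $P_2$, each of trace at most $1/3$. Then
\[\xi^*\eta=\sum_{a,b,c}(e_a\xi f_b)^*(e_a\eta f_c).\]
Fix $a,b,c$ and let $f=f_b\vee f_c$. Since $\tau(e_a)+\tau(f)\leq1$, there is a unitary $u\in M$ with $ufu^*\perp e_a$. Now $e_aP_1e_a$ and $ufP_2fu^*$ are Pinsker algebras with orthogonal units. By \eqref{eq:corner}, the first case applies to the vectors $e_a\xi f_bu^*$ and $e_a\eta f_cu^*$. It gives $(e_a\xi f_b)^*(e_a\eta f_c)\in L^1(fP_2f)$. Thus $\xi^*\eta\in L^1(P_2)$. Exchanging the roles of $P_1$ and $P_2$ gives $\xi\eta^*\in L^1(P_1)$.

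It follows that $|\xi|\in L^2(P_2)$, so $v=\lim_k\xi(|\xi|+1/k)^{-1}$ belongs to $\Sg(P_1,P_2)$. For $y\in P_1$ we get $v^*(yv)\in L^1(P_2)\cap M=P_2$. Similarly $vP_2v^*\subset P_1$. In particular $vv^*\in P_1$ and $v^*v\in P_2$. If $v\neq0$, the map $\phi(y)=v^*yv$ on the corner of $P_1$ cut by $vv^*$ shows that $P_1\prec P_2$.
\end{proof}

Call a Pinsker algebra \textit{exceptional} if it has no amenable direct summand. Non-zero corners of exceptional algebras are exceptional, by Lemma~\ref{lem:null}. If $Q$ is null without amenable direct summand, then $\Pi(Q)$ is exceptional: if $\Pi(Q)z$ is amenable for a central projection $z$, so is its subalgebra $Qz$, which is isomorphic to a direct summand of $Q$.

Here is the main step of the proof.

\begin{prop}\label{prop:universal}
If $M$ has an exceptional subalgebra, then it has an exceptional subalgebra $N$ such that $\Sg(P,N)\neq0$ for every exceptional $P$.
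\end{prop}

We need two lemmas. For unitaries $u_1,\ldots,u_n$ of a subalgebra $B$, let
\[\kappa(u)=1-\norm{\frac1n\sum_{i=1}^nu_i\otimes\overline{u_i}}_{\min}^{1/2}.\]
By the criterion of Connes and Haagerup \cite[Lemma 2.2]{haagerup}, if $B$ is not amenable, then there are a non-zero central projection $z\in B$ and a tuple $u$ of unitaries of $Bz$ with $\kappa(u)>0$. We also use Haagerup's Cauchy--Schwarz inequality \cite[Lemma 2.4]{haagerup}:
\begin{equation}\label{eq:CS}
\norm{\sum_i a_i\otimes\overline{b_i}}_{\min}\leq\norm{\sum_i a_i\otimes\overline{a_i}}_{\min}^{1/2}\norm{\sum_i b_i\otimes\overline{b_i}}_{\min}^{1/2}.
\end{equation}

\begin{lem}\label{lem:gap}
Let $B,Q\subset M$ be any subalgebras, and let $u_1,\ldots,u_n$ be unitaries of $B$. Then there is $\xi\in\Sg(Q,B)$ with
\[\kappa(u)\norm{1_B-\xi}_2^2\leq\frac1n\sum_{i=1}^n\norm{u_i-E_Q(u_i)}_2^2.\]
\end{lem}
\begin{proof}
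Denote the right-hand side by $\delta^2$. Put $p=1_B$, $q=1_Q$ and $y_i=E_Q(u_i)$, so that $\norm{y_i}\leq1$. Consider the contraction
\[T\zeta=\frac1n\sum_{i=1}^ny_i\zeta u_i^*,\qquad\zeta\in qL^2(M)p.\]
It leaves invariant both $\Sg(Q,B)$ and the space of coarse vectors. On the latter, \eqref{eq:CS} bounds its norm by
\[\norm{\frac1n\sum_i y_i\otimes\overline{u_i}}_{\min}\leq1-\kappa(u).\]
Write $qp=\xi+\xi'$, with $\xi\in\Sg(Q,B)$ and $\xi'$ coarse. We have
\[\langle T(qp),qp\rangle=\frac1n\sum_i\tau(y_iu_i^*)=\frac1n\sum_i\norm{y_i}_2^2=\tau(p)-\delta^2,\]
and therefore
\[\tau(p)-\delta^2\leq\norm{\xi}_2^2+(1-\kappa(u))\norm{\xi'}_2^2=\norm{qp}_2^2-\kappa(u)\norm{\xi'}_2^2.\]
This says that $\norm{(1-q)p}_2^2+\kappa(u)\norm{\xi'}_2^2\leq\delta^2$. The lemma follows, because $p-\xi$ is the orthogonal sum of $(1-q)p$ and $\xi'$, and $\kappa(u)\leq1$.
\end{proof}

In particular, a non-amenable subalgebra is never mutually coarse with itself.

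\begin{lem}\label{lem:countable}
Any family $(B_j)_{j\in J}$ of pairwise mutually coarse non-amenable subalgebras of $M$ is countable.
\end{lem}
\begin{proof}
For each $j$, choose a non-zero central projection $z_j\in B_j$ and a tuple $u^j$ of unitaries of $B_jz_j$ with $\kappa(u^j)>0$. Let $J_{n,m}$ be the set of $j$ for which $u^j$ has length $n$ and $\kappa(u^j)\tau(z_j)\geq1/m$. These countably many sets cover $J$.

Let $j\neq k$ belong to $J_{n,m}$. Since $\Sg(B_k,B_jz_j)=0$, Lemma~\ref{lem:gap} gives
\[\frac1m\leq\kappa(u^j)\tau(z_j)\leq\frac1n\sum_i\norm{u_i^j-E_{B_k}(u_i^j)}_2^2\leq\frac1n\sum_i\norm{u_i^j-u_i^k}_2^2.\]
So the tuples $u^j$, $j\in J_{n,m}$, are uniformly separated in the separable Hilbert space $L^2(M)^n$. Hence $J_{n,m}$ is countable.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:universal}]
Take a maximal family of pairwise mutually coarse exceptional algebras. By Lemma~\ref{lem:countable}, we can list it as a finite or infinite sequence $N_1,N_2,\ldots$. Each $N_j$ is of type II$_1$, so it has a projection $f_j$ with central support $1_{N_j}$ and $\tau(f_j)\leq2^{-j}$. Choose unitaries $w_j\in M$ such that the projections $w_jf_jw_j^*$ are pairwise orthogonal. By Lemma~\ref{lem:null}, we can define the exceptional algebra
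\[N=\Pi\Big(\bigoplus_j w_jf_jN_jf_jw_j^*\Big).\]

Suppose that $P$ is exceptional and mutually coarse with $N$. Then it is mutually coarse with each $w_jf_jN_jf_jw_j^*$, so $\Sg(P,N_j)f_j=0$ by \eqref{eq:corner}. Since $\Sg(P,N_j)$ is a right $N_j$-module and $f_j$ has full central support, $\Sg(P,N_j)=0$ for all $j$. Thus $P$ is not in the family and can be added to it, which contradicts maximality.
\end{proof}

The following lemma gives part (3) of the Theorem. The unitary group $\mathcal U(M)$ carries the $\norm{\cdot}_2$-topology, in which it is a Polish space.

\begin{lem}\label{lem:generic}
Suppose that $h(M)>0$, and let $P$ be a Pinsker algebra or $P=\mathbb C1$. Then $W^*(u)\not\prec P$ for all $u$ in a dense $G_\delta$ subset of $\mathcal U(M)$.
\end{lem}
\begin{proof}
We first show that $M\not\prec P$. This is clear for $P=\mathbb C1$. Let $P$ be a Pinsker algebra, and suppose that $\phi:eMe\to fPf$ and $v$ witness $M\prec P$. Then $g=v^*v\leq f$ commutes with $\phi(eMe)$. Together with a unital diffuse abelian subalgebra of $\phi(eMe)$, it generates an abelian algebra which meets $fPf$ diffusely. By Lemma~\ref{lem:null}, $g\in P$. Hence $gMg=v^*Mv=\phi(eMe)g$ lies in $P$, and so it is null.

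Shrink $g$ so that $\tau(g)=1/k$, and identify $M$ with $\mathbb M_k(gMg)$. The algebra $D$ of diagonal matrices is null by Lemma~\ref{lem:null}. If $A$ is a masa of $gMg$, then $\mathbb M_k(A)$ is amenable and meets $D$ diffusely. These two algebras generate $M$, so $h(M)\leq0$, a contradiction.

For a finite set $F\subset M$ and $\varepsilon>0$, consider the open set
\[U(F,\varepsilon)=\bigcup_{m\geq1}\Big\{u\in\mathcal U(M):\max_{x,y\in F}\norm{E_P(xu^my)}_2<\varepsilon\Big\}.\]
We claim that it is dense. Given $u\in\mathcal U(M)$ and $m\geq1$, choose a unitary $u_0$ with $u_0^m=1$ and $\norm{u-u_0}\leq\pi/m$. Let $e_j$ be the non-zero eigenprojections of $u_0$. Since $e_jMe_j\not\prec P$ for each $j$, there is a unitary $w\in\bigoplus_je_jMe_j$ with $\norm{E_P(xwy)}_2<\varepsilon$ for all $x,y\in F$. Write $w=\exp(ia)$, where $a=a^*$ commutes with $u_0$ and $\norm a\leq\pi$. Then $u'=u_0\exp(ia/m)$ satisfies $(u')^m=w$ and $\norm{u-u'}\leq2\pi/m$. This proves the claim.

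Now intersect the sets $U(F_l,1/l)$, where the $F_l$ increase to a $\norm{\cdot}_2$-dense subset of the unit ball of $M$. By Baire's theorem we obtain a dense $G_\delta$. For $u$ in this set, a sequence of powers of $u$ shows that $W^*(u)\not\prec P$.
\end{proof}

\begin{proof}[Proof of the Theorem]
Let $N$ be given by Proposition~\ref{prop:universal}, or let $N=0$ if $M$ has no exceptional subalgebra.

(1) The algebra $P=\Pi(Q)$ is exceptional. Take a maximal family $(v_k)$ of non-zero partial isometries in $\Sg(P,N)$ with orthogonal ranges. It is countable, and $v_kv_k^*\in P$ by Proposition~\ref{prop:link}. Suppose that $g=1_Q-\sum_kv_kv_k^*$ is not zero. Then $gPg$ is exceptional, so
\[g\,\Sg(P,N)=\Sg(gPg,N)\neq0.\]
The polar part of a non-zero vector in this space enlarges the family, a contradiction. Hence $g=0$. For $y\in Q$, both $v_k$ and $yv_l$ lie in $\Sg(P,N)$, so $v_k^*yv_l\in N$ by Proposition~\ref{prop:link}.

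(2) Let $P=\Pi(A)$. If $P$ is not amenable, then one of its direct summands is exceptional, so $\Sg(P,N)\neq0$. Proposition~\ref{prop:link} gives $P\prec N$. Since unitaries of $A$ are unitaries of $P$, we get $A\prec N$, contrary to the assumption. Thus $P$ is amenable. An amenable subalgebra which meets $P$ diffusely is null, so it lies in $P$. This applies to every amenable algebra containing $A$, so $P$ is the unique maximal amenable extension of $A$. It is coarse by (H4).

(3) Apply Lemma~\ref{lem:generic} to $\mathbb C1$, and to $N$ if $N\neq0$. The condition $W^*(u)\not\prec\mathbb C1$ says that $W^*(u)$ is diffuse.

For the last assertion, by Lemma~\ref{lem:countable} it is enough to show that two unital Pinsker factors $P_1,P_2$ with $\Sg(P_1,P_2)\neq0$ are unitarily conjugate. By Zorn's lemma, the closed space $\Sg(P_1,P_2)$ contains a partial isometry $v$ which is maximal under extension. If $v$ is not unitary, then $e=1-vv^*\in P_1$ and $f=1-v^*v\in P_2$ are both non-zero. As $P_1$ and $P_2$ are factors, $e\,\Sg(P_1,P_2)f\neq0$, and Proposition~\ref{prop:link} lets us extend $v$. So $v$ is unitary, and $vP_2v^*=P_1$.
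\end{proof}

The same estimate gives a stable form of absorption. The hypothesis of a diffuse intersection is replaced by an approximate condition on finitely many elements.

\begin{thm}\label{thm:stable}
Let $P\subset M$ be a Pinsker algebra with unit $p$, and let $u_1,\ldots,u_n$ be unitaries of $P$ with $\kappa(u)>0$. Let $Q\subset M$ be null, and let $\varepsilon\geq0$ satisfy
\[\frac1n\sum_{i=1}^n\norm{u_i-E_Q(u_i)}_2^2\leq\kappa(u)\,\varepsilon^2.\]
Then there is a partial isometry $v\in M$ with $\norm{v-p}_2\leq2\varepsilon$ and $v^*Qv\subset P$. In particular, $\norm{pyp-E_P(y)}_2\leq4\varepsilon\norm y$ for all $y\in Q$.
\end{thm}
\begin{proof}
By Lemma~\ref{lem:gap}, applied to $P$ and $\Pi(Q)\supset Q$, there is $\xi\in\Sg(\Pi(Q),P)$ with $\norm{\xi-p}_2\leq\varepsilon$. Its polar part $v$ satisfies $v^*Qv\subset P$, by Proposition~\ref{prop:link}. Since $\xi=\xi p$ and $\operatorname{Re}\tau(\xi)\leq\tau(|\xi|)$, we have $\norm{\,|\xi|-p}_2\leq\norm{\xi-p}_2$. Hence
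\[\norm{v-\xi}_2=\norm{v(p-|\xi|)}_2\leq\varepsilon,\]
and $\norm{v-p}_2\leq2\varepsilon$. Finally, $pyp$ is within $4\varepsilon\norm y$ of the element $v^*yv$ of $P$, and $E_P(pyp)=E_P(y)$.
\end{proof}

For free products we use one more result, due to Hayes, Jekel, Nelson and Sinclair \cite[Theorem A]{HJNS}. Its proof is based on concentration of measure.
\begin{enumerate}
\item[(H5)] Let $B_1,B_2$ be separable Connes embeddable tracial von Neumann algebras. If $Q\subset B_1*B_2$ meets $B_1$ diffusely and $h(Q:B_1*B_2)\leq0$, then $Q\subset B_1$.
\end{enumerate}
The next theorem is a stable version of (H5). There is no condition on the entropy of $B$, and $Q\cap B$ may be trivial.

\begin{thm}\label{thm:free}
Let $M=B*C$, where $B$ is a II$_1$ factor and $C$ is tracial, both separable and Connes embeddable. Let $Q\subset M$ be null, and let $u_1,\ldots,u_n$ be unitaries of $Q$ with $\kappa(u)>0$. Then
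\[\sup_{y\in Q,\ \norm y\leq1}\norm{y-E_B(y)}_2^2\leq\frac{100}{\kappa(u)}\cdot\frac1n\sum_{i=1}^n\norm{u_i-E_B(u_i)}_2^2.\]
\end{thm}
\begin{proof}
Let $\widetilde M=B*C*C'=M*C'$, where $C'$ is a second copy of $C$. Both $M$ and $\widetilde M$ are II$_1$ factors, and they are Connes embeddable because this property passes to free products. Let $\beta$ be the automorphism of $\widetilde M$ which fixes $B$ and exchanges $C$ and $C'$. For $y\in M$ we have $E_M(\beta(y))=E_B(y)$, so
\begin{equation}\label{eq:flip}
\begin{split}
\norm{\beta(y)-E_M(\beta(y))}_2&=\norm{y-E_B(y)}_2,\\
\norm{y-\beta(y)}_2^2&=2\norm{y-E_B(y)}_2^2.
\end{split}
\end{equation}

By (H1), $Q$ and $\beta(Q)$ are null in $\widetilde M$. Put $q=1_Q$ and $q'=\beta(q)$, and let $P$ be the Pinsker algebra of $Q$ computed in $\widetilde M$. If $A\subset M$ is diffuse abelian with unit $1-q$, then (H5) applies to $P\oplus A\subset M*C'$. Therefore $P\subset M$.

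Define $\varepsilon\geq0$ by $\kappa(u)\varepsilon^2=\frac1n\sum_i\norm{u_i-\beta(u_i)}_2^2$. Theorem~\ref{thm:stable}, applied in $\widetilde M$ to $P$ and $\beta(Q)$, gives a partial isometry $v$ with $\norm{v-q}_2\leq2\varepsilon$ and $v^*\beta(Q)v\subset M$. For each $i$,
\[\norm{(1-q')q}_2=\norm{(1-q')u_i}_2\leq\norm{u_i-\beta(u_i)}_2.\]
Since $\tau(q)=\tau(q')$, it follows that $\norm{q-q'}_2=\sqrt2\,\norm{(1-q')q}_2\leq\sqrt2\,\varepsilon$. Thus, for $y\in Q$ with $\norm y\leq1$, \eqref{eq:flip} yields
\[\norm{y-E_B(y)}_2\leq\norm{q'\beta(y)q'-v^*\beta(y)v}_2\leq2\norm{v-q'}_2\leq7\varepsilon.\]
By \eqref{eq:flip} again, $\kappa(u)\varepsilon^2=\frac2n\sum_i\norm{u_i-E_B(u_i)}_2^2$, and the inequality follows.
\end{proof}

This gives a criterion for the algebra $N$ to vanish.

\begin{cor}\label{cor:PT}
Let $B$ and $C$ be as in Theorem~\ref{thm:free}. Suppose that there are unital embeddings $\theta_k:B\to B*C$ such that $\norm{\theta_k(x)-x}_2\to0$ for all $x\in B$, and each $E_B\circ\theta_k$ is compact on $L^2(B)$. Then every null subalgebra of $B$ is amenable. Consequently every unital diffuse amenable subalgebra of $B$ has a unique maximal amenable extension, which is coarse.
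\end{cor}
\begin{proof}
Suppose that $Q\subset B$ is null and not amenable. Passing to a direct summand, we may assume that it has a tuple $u$ of unitaries with $\kappa(u)>0$. By (H1), $\theta_k(Q)$ is null in $B*C$. Also $\kappa(\theta_k(u))=\kappa(u)$, and $\theta_k(u_i)\to u_i\in B$. By Theorem~\ref{thm:free}, there is $k$ such that
\[\norm{\theta_k(w)-E_B(\theta_k(w))}_2\leq\tfrac12\norm{1_Q}_2\]
for every unitary $w$ of $Q$. Since $Q$ is diffuse, we can let $w$ tend weakly to $0$. By compactness, the left-hand side then tends to $\norm{1_Q}_2$, a contradiction. So $N=0$ for the factor $B$, and part (2) of the Theorem applies to every $A$.
\end{proof}

\begin{rem}
Let $B=L(\mathbb F_r)$ with $2\leq r<\infty$, generated by free semicircular elements $s_1,\ldots,s_r$. Let $C$ be a second copy, with generators $t_1,\ldots,t_r$. The formula $\theta_k(s_j)=\cos(1/k)s_j+\sin(1/k)t_j$ defines an embedding of $B$ in $B*C$. The map $E_B\circ\theta_k$ multiplies the $l$-th level of the full Fock space by $\cos^l(1/k)$, so it is compact. Hence Corollary~\ref{cor:PT} recovers the conjectures of Peterson--Thom and Popa, first proved in \cite{hayes22,BC,BoC}. The only results on microstates used here are (H1)--(H5).
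\end{rem}

\begin{rem}
The hypotheses in the Theorem are needed.
\begin{itemize}
\item Let $M=M_1*M_2*\cdots$, where each $M_j$ is a copy of $L(\mathbb F_2)\overline{\otimes}R$ and $R$ is the hyperfinite II$_1$ factor. If $a,b$ generate $\mathbb F_2$, then the amenable algebras $W^*(a)\overline{\otimes}R$ and $W^*(b)\overline{\otimes}R$ contain $1\otimes R$ and generate $M_j$. So the condition $A\not\prec N$ cannot be removed from (2).
\item In the same example, each $M_j$ is null by (H3) and is a Pinsker algebra by (H5). The $M_j$ are mutually coarse, by freeness. So ``countably many'' cannot be replaced by ``finitely many''.
\item Amenable Pinsker algebras cannot be counted in this way. If $h(M)>0$ and countably many Pinsker algebras are given, then for generic $u$ the algebra $\Pi(W^*(u))$ is amenable and mutually coarse with all of them. This follows from the Theorem, Lemma~\ref{lem:generic} and Proposition~\ref{prop:link}.
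\end{itemize}
\end{rem}

\begin{rem}
If $M$ is non-amenable and $h(M)\leq0$, one can take $N=M$, and the Theorem gives no information. In particular, we do not settle the extension of the Peterson--Thom conjecture to all hyperbolic groups proposed in \cite[Conjecture 5.7]{ACFI}.
\end{rem}

\end{document}
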